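\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}

\title{A Ray--Knight theorem for fractional Brownian motion\\ and stochastic time-fractional diffusion equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

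\begin{abstract}
Let $L$ be the local time of an $\R^D$-valued Gaussian field with $N$ parameters and index $\rho<N/D$. The fields we treat include fractional Brownian motion and the temporal and spatial processes of stochastic time-fractional diffusion equations. We construct a fractional Gaussian field $Z$ on $\R^D$, of index $(N/\rho-D)/2$, such that the increments of $L$ equal $\sqrt L$ times those of $Z$, up to an error of strictly higher order, almost surely and uniformly in the level. This extends the martingale part of the Ray--Knight theorem to fields with no Markov property. It yields the exact modulus of continuity of $L$ in the level, with its constant, as well as laws of the iterated logarithm and the power variation. We also prove that, simultaneously for all levels, a level set either carries local time or has boundedly many points. Finally, fractional Brownian motion has points of increase if and only if $\rho>1/2$, and its local time is almost surely positive throughout the interior of its range if and only if $\rho\le1/2$.

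\medskip\noindent\textit{Keywords.} Local time; Ray--Knight theorem; fractional Brownian motion; stochastic time-fractional diffusion equations; strong local nondeterminism; modulus of continuity; level sets; points of increase.

\medskip\noindent\textit{2020 Mathematics Subject Classifications.} Primary 60J55, 60G17; Secondary 60G15, 60G22, 60H15.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the local times of fractional Brownian motion (fBm) and of the solution to
\begin{equation}\label{E:fde}
\Big(\partial_t^\beta+\frac\nu2(-\Delta)^{\alpha/2}\Big)u(t,x)=I_t^\gamma\big[\dot W(t,x)\big],\qquad t>0,\ x\in\R^d,
\end{equation}
with zero initial data. Here $\partial_t^\beta$ is the Caputo derivative, $I_t^\gamma$ is the Riemann--Liouville integral, and $\dot W$ is a Gaussian noise with spectral density $|\tau|^{1-2H}|\xi|^{\ell-d}$. Chen, Lee and Xia \cite{CLX} established strong local nondeterminism (SLND) for $u$ in time and in space. They derived moduli of continuity and laws of the iterated logarithm for $u$, and named local times as a further application.

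Recall that the \emph{local time} of a field $X:T\subset\R^N\to\R^D$ on $J\subset T$ is the density in
\[
\int_J\psi(X(t))\ud t=\int_{\R^D}\psi(x)L(x,J)\ud x .
\]
Berman \cite{Ber} introduced local nondeterminism in order to study this object. Our aim is to describe the random function $x\mapsto L(x):=L(x,T)$: how it oscillates, and where it vanishes.

\subsection{Motivation}

\paragraph{Brownian motion.} For Brownian motion both questions are answered by the theorems of Ray \cite{Ray} and Knight \cite{Kni}. In the fixed-time form due to Perkins \cite{Per}, there is a Brownian motion $B$, indexed by the level, such that
\begin{equation}\label{E:RK}
\mathrm dL(x)=2\sqrt{L(x)}\ud B(x)+\text{a term of finite variation}.
\end{equation}
This structure explains the exact modulus of continuity of $L$ \cite{McK,Ray} and its quadratic variation \cite{BY,Per}. The Ray--Knight theorems also show that $L>0$ in the interior of the range, which is closely tied to the absence of points of increase \cite{DEK}. Exact moduli are known for the local times of many other Markov processes \cite{Bar,MR}. The proofs rely on the Markov property.

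\paragraph{Gaussian fields.} Local nondeterminism gives upper bounds on the moments of local times. In the set variable $J$ these lead to sharp H\"older conditions \cite{Xiao}. In the level variable, for a field of index $\rho$, they give H\"older continuity of every order below $1\wedge\frac12(N/\rho-D)$; see \cite{Ber,Pitt,GH,Xiao}. Central limit theorems for additive functionals of fBm \cite{HNX,JNNP} describe the fluctuations near one fixed level in distribution. To our knowledge, no pathwise analogue of \eqref{E:RK} and no exact modulus in the level were known for fBm of any index $\rho\ne1/2$. We are also not aware of an earlier determination of the set $\{L>0\}$, or of the indices for which fBm has points of increase.

\subsection{The Gaussian fields}

Let $T\subset\R^N$ be a compact rectangle with nonempty interior $T^\circ$. Let $X=(X_1,\dots,X_D)$ be a continuous centered Gaussian field on $T$ with i.i.d.\ coordinates. We write $\widehat\mu(\zeta)=\int e^{-i\zeta\cdot t}\mu(\mathrm dt)$.

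\begin{hypothesis}\label{H}
There are $\rho\in(0,1)$, $c_0,\eta_0>0$, an even integrable $f\ge0$, and a symmetric $S\in C_c^\infty(\R^{2N})$ with the following properties.
\begin{enumerate}[\rm (i)]
\item $\E[X_1(t)X_1(t')]=\int e^{i\zeta\cdot(t-t')}f(\zeta)\ud\zeta+S(t,t')$ on $T\times T$, and
\[
f(\zeta)=c_0|\zeta|^{-N-2\rho}\big(1+O(|\zeta|^{-\eta_0})\big)\qquad\text{as }|\zeta|\to\infty .
\]
\item For every nonzero real distribution $\mu$ supported in $T$,
\[
\cE(\mu):=\int|\widehat\mu|^2f\ud\zeta+\langle\mu\otimes\mu,S\rangle\in(0,\infty].
\]
\end{enumerate}
\end{hypothesis}

Condition (ii) says that $X_1$ satisfies no linear constraint on $T$. For points of increase we will use a stronger form of (i):
\begin{equation}\label{E:strong}
f(\zeta)=c_0|\zeta|^{-N-2\rho}+O(|\zeta|^{-m})\quad\text{as }|\zeta|\to\infty,\text{ for every }m.
\end{equation}
For \eqref{E:fde} we assume $\alpha,\nu>0$, $\beta\in(0,2)$, $\gamma\ge0$, $H\in[1/2,1)$ and $\ell\in(0,2d)$. We also assume that
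\[
\rho_{\rm t}:=\beta+\gamma+H-1-\frac{\ell\beta}{2\alpha}\qquad\text{and}\qquad
\rho_{\rm x}:=\min\Big\{\frac{\alpha\rho_{\rm t}}\beta,\ \alpha-\frac\ell2\Big\}
\]
are positive, which is the solvability condition of \cite{CLX}.

\begin{proposition}\label{P:ex}
Hypothesis~\ref{H} holds when $X_1$ is any of the following:
\begin{enumerate}[\rm (a)]
\item standard fBm, with $X_1(0)=0$ and $\E(X_1(t)-X_1(t'))^2=|t-t'|^{2\rho}$, where $0\notin T$;
\item the Riemann--Liouville process $\int_0^t(t-w)^{\rho-1/2}\ud B(w)$, where $T\subset(0,\infty)$;
\item the temporal process $u(\cdot,x_0)$, where $T\subset(0,\infty)$ and $\rho=\rho_{\rm t}<1$;
\item the spatial process $u(t_0,\cdot)$, where $t_0>0$, $\rho=\rho_{\rm x}<1$ and $\gamma+H\ne1$.
\end{enumerate}
In cases {\rm (a)--(c)}, condition \eqref{E:strong} holds as well.
\end{proposition}
\begin{proof} See Appendix~\ref{A:ex}. \end{proof}

\subsection{Main results}

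From now on we assume Hypothesis~\ref{H} and
\[
Q:=N/\rho>D,\qquad\text{and we set}\qquad\theta:=\frac{Q-D}2 .
\]
For fBm, $Q>D$ is the whole range in which a local time exists, since points are polar otherwise \cite{Tal}; see \cite{HLX} for recent work on the critical dimension. Put
\[
\sigma^2:=\lim_{t'\to t}\frac{\E(X_1(t)-X_1(t'))^2}{|t-t'|^{2\rho}},\qquad
c_*:=\int_{\R^N}e^{-\sigma^2|z|^{2\rho}/2}\ud z .
\]
The role of $2B$ in \eqref{E:RK} is played by the continuous centered Gaussian field $Z$ on $\R^D$ with
\begin{equation}\label{E:Z}
\E[Z(x)Z(y)]=\frac{c_*}{(2\pi)^D}\int_{\R^D}\frac{e^{i\xi\cdot(x-y)}}{(1+|\xi|^2)^{Q/2}}\ud\xi .
\end{equation}
Its paths are locally in $C^{\theta-\eps}$ for every $\eps>0$. If $\theta<1$, it is a multiple of fBm of index $\theta$ plus a $C^1$ function. We write $\Delta_hg(x)=g(x+h)-g(x)$.

\begin{theorem}[Ray--Knight theorem]\label{T:RK}
On an extension of the probability space there is a Gaussian field $Z$ with covariance \eqref{E:Z} such that the following hold.
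\begin{enumerate}[\rm (i)]
\item For every integer $n>\theta$ there is $\eta>0$ such that
\begin{equation}\label{E:main}
\sup_{x\in\R^d,\ 0<|h|\le1}\frac{\big|\Delta_h^nL(x)-\sqrt{L(x)}\,\Delta_h^nZ(x)\big|}{|h|^{\theta+\eta}}<\infty\qquad\text{a.s.}
\end{equation}
\item For some $\eta>0$, the function $2\sqrt L-Z$ is a.s.\ locally of class $C^{\theta+\eta}$ on the open set $\{L>0\}$.
\end{enumerate}
\end{theorem}
\begin{proof} See Section~\ref{S:RK}. \end{proof}

For Brownian motion, $\theta=1/2$ and $c_*=4$, in agreement with \eqref{E:RK}. For the stochastic heat equation with space-time white noise, the temporal process has $\rho=1/4$. With $D=1$ we get $\theta=3/2$, so the square root of its local time oscillates like an integrated Brownian motion.

Our second result describes the levels at which the local time vanishes. A rectangle is called rational if its vertices are.

\begin{theorem}[Levels without local time]\label{T:level}
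There is a nonrandom integer $M$ for which the following holds a.s. For every $x\in\R^d$, and for $J=T$ or any rational rectangle $J\subset T$,
\[
\text{either}\quad L(x,J)>0\quad\text{or}\quad\#\{t\in J^\circ:X(t)=x\}<M .
\]
\end{theorem}
\begin{proof} See Section~\ref{S:level}. \end{proof}

Monrad and Pitt \cite{MP} showed that the level sets of fBm have dimension $N-\rho D$ simultaneously for all levels with positive local time. Theorem~\ref{T:level} accounts for all the other levels.

For real-valued fields we can go further. When $N=D=1$, we call $t\in T^\circ$ a \emph{point of increase} if $X(w)\le X(t)\le X(w')$ for all $w\le t\le w'$ in some neighborhood of $t$.

\begin{theorem}[Positivity and points of increase]\label{T:inc}
Let $D=1$ and $\mathcal O:=(\min_TX,\max_TX)$.
\begin{enumerate}[\rm (i)]
\item If $N\ge2$, then $\{L>0\}=\mathcal O$ a.s.
\item If $N=1$, \eqref{E:strong} holds and $\rho\le1/2$, then a.s.\ $X$ has no point of increase and $\{L>0\}=\mathcal O$.
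\item If $N=1$, \eqref{E:strong} holds and $\rho>1/2$, then a.s.\ the points of increase are dense in $T$. With positive probability $L$ vanishes somewhere in $\mathcal O$.
\end{enumerate}
\end{theorem}
\begin{proof} See Section~\ref{S:inc}. \end{proof}

\subsection{Applications: sample path properties of the local time}

In this subsection $\theta<1$. For $N=D=1$ this means $\rho>1/3$. Set
\[
\sigma_*^2:=\frac{2c_*}{(2\pi)^D}\int_{\R^D}\frac{1-\cos\xi_1}{|\xi|^Q}\ud\xi .
\]
For standard fBm with $N=D=1$,
\[
\theta=\frac{1-\rho}{2\rho},\qquad
\sigma_*^2=\frac{2^{1+1/(2\rho)}\,\Gamma(1+1/(2\rho))}{\Gamma(1/\rho)\sin(\pi\theta)} .
\]

\begin{corollary}[Uniform modulus of continuity]\label{C:MC}
Almost surely,
\[
\lim_{\eps\to0}\ \sup_{0<|x-y|\le\eps}\frac{|L(x)-L(y)|}{|x-y|^\theta\sqrt{2D\log(1/|x-y|)}}=\sigma_*\sqrt{\max L}.
\]
\end{corollary}

\begin{corollary}[Laws of the iterated logarithm]\label{C:LIL}
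For each $x\in\R^D$, almost surely,
\begin{align*}
\limsup_{h\to0}\frac{|\Delta_hL(x)|}{|h|^\theta\sqrt{2\log\log(1/|h|)}}&=\sigma_*\sqrt{L(x)},\\
\liminf_{\eps\to0}\ \sup_{|h|\le\eps}\frac{|\Delta_hL(x)|}{\eps^\theta(\log\log(1/\eps))^{-\theta/D}}&=\kappa_{\theta,D}\,\sigma_*\sqrt{L(x)} .
\end{align*}
Here $\kappa_{\theta,D}\in(0,\infty)$ is the constant in Chung's law for standard fBm of index $\theta$ with $D$ parameters.
\end{corollary}

\begin{corollary}[Power variation]\label{C:var}
If $D=1$ and $\mathcal N$ is standard normal, then almost surely
\[
\lim_{j\to\infty}\sum_{k\in\mathbb Z}\big|L((k+1)2^{-j})-L(k2^{-j})\big|^{1/\theta}
=\E|\sigma_*\mathcal N|^{1/\theta}\int_\R L(x)^{1/(2\theta)}\ud x .
\]
\end{corollary}

\begin{remark}
For fBm on a rectangle containing the origin, stationarity of increments shows that $L$ is, in law, a random translate of a local time covered above. So Theorems~\ref{T:level} and~\ref{T:inc} and Corollaries~\ref{C:MC} and~\ref{C:var} hold for such rectangles too.
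\end{remark}

\subsection{Related work and further directions}

The closest earlier results to Theorem~\ref{T:RK} are the mixed normal limit theorems of Hu, Nualart and Xu \cite{HNX} and of Jaramillo, Nourdin, Nualart and Peccati \cite{JNNP}. The latter paper uses a martingale representation in time and identifies the limit of its bracket. We instead reveal the field scale by scale, which works for any number of parameters. We then estimate the bracket as an operator acting on all levels at once. An estimate in operator norm allows us to construct a single field $Z$ that serves at every level and every scale.

Several ingredients have precedents. Lemma~\ref{L:dec} adapts the decompositions of log-correlated fields in \cite{JSW,AJJ}. Coupling a martingale to a Gaussian one through the square roots of their brackets is used in finite dimensions in \cite{EMZ}. The form of \eqref{E:main} resembles the local linearization of nonlinear SPDEs \cite{FKM}. The use of many good scales around every point in Section~\ref{S:level} is in the spirit of \cite{Tal}. Comparisons of the solution to \eqref{E:fde} with fields having stationary increments appear in \cite{GSWX}. For $\rho<1/2$, the absence of points of increase is a short consequence of Molchan's theorem \cite{Mol} and Slepian's inequality.

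\paragraph{Scope and limitations.} Theorem~\ref{T:RK} identifies the rough part of $L$. Unlike the Brownian theorems, it does not identify the full law of $L$, and $Z$ is not independent of $L$. We do not optimize $\eta$ or $M$, and we do not find the dimension of the set of points of increase. For \eqref{E:fde}, we do not treat $\beta=2$, the critical index $\rho=1$, or the local time of the joint space-time field.

\subsection*{Organization of the paper}

Section~\ref{S:pre} decomposes $X$ into scales and writes $L$ as the limit of a martingale. Section~\ref{S:bracket} finds the asymptotics of its bracket. Sections~\ref{S:RK}, \ref{S:level} and~\ref{S:inc} prove the three theorems, and Section~\ref{S:cor} proves the corollaries. Appendix~\ref{A:ex} verifies Hypothesis~\ref{H} for the examples.

\section{Some preliminaries---Decomposition into scales}\label{S:pre}

We write $|\cdot|$ for Euclidean and Hilbert norms and for Lebesgue measure. We write $\|\cdot\|_p$ for the norm in $L^p(\Omega)$, $2\le p<\infty$, of a scalar or Hilbert-valued variable. Constants in $\lesssim$ may depend on the law of $X$, on $p$ and on orders of differentiation, but never on scales or levels. Exponents denoted by $\eta,\eta_1,\eta_2,\dots$ are positive and \emph{do not depend on $p$}. The centered Gaussian density on $\R^D$ with covariance $vI$ is $\mathsf p_v$.

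\subsection{A finite-range decomposition}

For $s\in\R$ let
\[
\delta_s:=e^{-s},\qquad r_s:=\delta_s^{1/\rho},\qquad\text{so that }r_s^N=\delta_s^Q .
\]
Fix $\eta_1$ with $\rho\eta_1<\min\{\eta_0,2-2\rho\}$. Let $\phi\ne0$ be smooth, radial and supported in $\{|z|<1/2\}$, and put $k=\phi*\phi$. By scaling, for $a\ge0$,
\begin{equation}\label{E:scale}
(2\pi)^{-N}\int_\R\delta_s^{2+a}r_s^N\,\widehat k(r_s\zeta)\ud s=C_a|\zeta|^{-N-2\rho-\rho a},\qquad C_a>0 .
\end{equation}
Normalize $\phi$ so that $C_0=c_0$. Given $s_*\ge0$, set
\[
b_s:=(1-\delta_s^{\eta_1})\mathbf 1_{\{s\ge s_*\}},\qquad K_s(z):=b_s\delta_s^2\,k(z/r_s).
\]

\begin{lemma}\label{L:dec}
For some $s_*$, the kernel $\E[X_1(t)X_1(t')]-\int_0^\infty K_s(t-t')\ud s$ is the covariance of a centered Gaussian field $V_1$ on $T$, and
\begin{equation}\label{E:V}
\E(V_1(t)-V_1(t'))^2\lesssim|t-t'|^{\rho(2+\eta_1)}.
\end{equation}
\end{lemma}

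\begin{proof}
Let $f_{s_*}$ be the spectral density of $\int_0^\infty K_s\ud s$. It is integrable and decreases to $0$ as $s_*\to\infty$. Put $2m=N+2\rho+\rho\eta_1$. The part $s<0$ of \eqref{E:scale} decays rapidly in $\zeta$, so $f-f_0\sim C_{\eta_1}|\zeta|^{-2m}$. Hence there are $c,R>0$ such that
\begin{equation}\label{E:gap}
f(\zeta)-f_{s_*}(\zeta)\ge c|\zeta|^{-2m}\qquad\text{for all }|\zeta|>R,\ s_*\ge0 .
\end{equation}
Suppose that the kernel is positive semidefinite for no $s_*$. Then there are finitely supported signed measures $\mu_n$ on $T$, of norm $1$ in the Sobolev space $H^{-m-1}$, such that
\begin{equation}\label{E:neg}
\int|\widehat\mu_n|^2(f-f_n)\ud\zeta+\langle\mu_n\otimes\mu_n,S\rangle<0 .
\end{equation}
Since $T$ is compact, the last term and $\sup_{|\zeta|\le R}|\widehat\mu_n|$ are bounded in $n$. By \eqref{E:gap}, $(\mu_n)$ is then bounded in $H^{-m}$. By Rellich's theorem a subsequence converges in $H^{-m-1}$ to some $\mu\ne0$ supported in $T$, and $\widehat\mu_n\to\widehat\mu$ locally uniformly. Apply Fatou's lemma on $|\zeta|>R$ and dominated convergence on $|\zeta|\le R$ in \eqref{E:neg}. We get $\cE(\mu)\le0$, which contradicts Hypothesis~\ref{H}(ii).

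The bound \eqref{E:V} holds because $S$ is smooth, $f-f_{s_*}=O(|\zeta|^{-2m})$ at infinity, and $\rho(2+\eta_1)<2$.
\end{proof}

Let $V$ consist of $D$ independent continuous copies of $V_1$. In Sections~\ref{S:pre}--\ref{S:level}, $W$ denotes an independent $\R^D$-valued white noise on $\R_+\times\R^N$. We also view $W$ as a cylindrical Brownian motion on $\mathsf F:=L^2(\R^N;\R^D)$. Define
\[
Y^s(t):=\int_0^s\!\!\int_{\R^N}\sqrt{b_a}\,\delta_ar_a^{-N/2}\phi\Big(\frac{t-w}{r_a}\Big)W(\mathrm da,\mathrm dw),\qquad X^s:=V+Y^s ,
\]
and let $\F_s$ be generated by $V$ and the noise up to time $s$. Then $X^\infty$ has the law of $X$, and we take $X=X^\infty$. A field $Z$ constructed on this space can be carried to an extension of the original one by the transfer theorem \cite[Theorem~6.10]{Kal}. We will often use that \emph{the noise at $(s,w)$ affects $X$ only at distance less than $r_s/2$ from $w$}.

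Put
\[
v_s:=\int_s^\infty K_a(0)\ud a,\qquad g_s(z):=\int_0^s\big(K_a(0)-K_a(z)\big)\ud a .
\]
Thus $v_s$ is the variance of a coordinate of $X(t)-X^s(t)$, and $2g_s(z)$ is that of a coordinate of $Y^s(t+z)-Y^s(t)$. For $s\ge0$ and $|z|\le1$ we have
\begin{equation}\label{E:vg}
v_s\asymp\delta_s^2,\quad g_s(z)\lesssim\delta_s^2\frac{|z|^2}{r_s^2},\quad
|z|^{2\rho}\lesssim g_\infty(z)=\frac{\sigma^2}2|z|^{2\rho}+O\big(|z|^{\rho(2+\eta_1)}\big).
\end{equation}
The second bound uses $\rho<1$. The last expansion follows from $f_{s_*}=c_0|\zeta|^{-N-2\rho}+O(|\zeta|^{-2m})$.

\subsection{The local time as a martingale limit}

\begin{lemma}\label{L:mom}
For Borel $A\subset T$, $x\in\R^d$, $0\le s\le\infty$ and positive $v\ge v_s$,
\[
\Big\|\int_A\mathsf p_v(x-X^s(t))\ud t\Big\|_p\lesssim|A|^{1-D/Q}.
\]
\end{lemma}

\begin{proof}
Given distinct $t,t_1,\dots,t_n\in T$, choose $a$ with $r_a=1\wedge\min_i|t-t_i|$. Then $X(t)-X^a(t)$ is independent of $(X^a(t),X(t_1),\dots,X(t_n))$. This gives the SLND bound
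\begin{equation}\label{E:SLND}
\Var\big(X_1(t)\mid X_1(t_1),\dots,X_1(t_n)\big)\ge v_a\gtrsim\min_i|t-t_i|^{2\rho}.
\end{equation}
Also $\Var X_1(t)\ge v_0$. So the density of $(X(t_1),\dots,X(t_n))$ is at most $C^n\prod_{j\ge2}\sum_{i<j}|t_j-t_i|^{-\rho D}$. Since $\int_A|t-t'|^{-\rho D}\ud t\lesssim|A|^{1-D/Q}$, the claim follows for $s=\infty$ and integer $p$, hence for all $p$. Conditioning on $\F_s$ gives it for $v>v_s$, and Fatou's lemma for $v=v_s$.
\end{proof}

Define
\[
L_s(x):=\int_T\mathsf p_{v_s}(x-X^s(t))\ud t .
\]
Since $\mathrm dv_s=-K_s(0)\ud s$, It\^o's formula and the stochastic Fubini theorem give
\begin{equation}\label{E:mart}
L_s(x)=L_0(x)+\int_0^s\langle\Gamma_a(x),\mathrm dW_a\rangle ,
\end{equation}
where $\Gamma_s(x)\in\mathsf F$ is the function
\[
w\mapsto-\sqrt{b_s}\,\delta_sr_s^{-N/2}\int_T\nabla\mathsf p_{v_s}(x-X^s(t))\,\phi\Big(\frac{t-w}{r_s}\Big)\ud t .
\]
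All derivatives of $L_0$ have deterministic bounds. For a multi-index $\mathbf j$ we have $|\nabla\partial^{\mathbf j}\mathsf p_{v_s}|^2\lesssim\delta_s^{-D-2-2|\mathbf j|}\mathsf p_{v_s}$. Young's inequality then gives $|\partial^{\mathbf j}\Gamma_s(x)|^2\lesssim\delta_s^{2\theta-2|\mathbf j|}L_s(x)$. By Lemma~\ref{L:mom},
\begin{equation}\label{E:Gamma}
\|\partial^{\mathbf j}\Gamma_s(x)\|_p\lesssim\delta_s^{\theta-|\mathbf j|}.
\end{equation}
The Burkholder--Davis--Gundy and Minkowski inequalities give, for predictable $\Phi$,
\begin{equation}\label{E:BDG}
\Big\|\int\langle\Phi_s,\mathrm dW_s\rangle\Big\|_p^2\lesssim\int\|\Phi_s\|_p^2\ud s .
\end{equation}
Hence $L_s(x)$ converges in every $L^p$ to a limit $L(x)$. With $\theta':=\theta\wedge\frac12$,
\begin{equation}\label{E:L}
\|L(x)\|_p\lesssim1,\qquad\|L(x)-L_s(x)\|_p\lesssim\delta_s^\theta,\qquad\|L(x)-L(y)\|_p\lesssim|x-y|^{\theta'}.
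\end{equation}
We take the version of $L$ that is locally H\"older of order $\theta'/2$. For $\psi\in C_c(\R^d)$ we have $\int\psi L_s=\E[\int_T\psi(X(t))\ud t\mid\F_s]$. So $L$ is the local time, and it vanishes outside $X(T)$. The same construction gives a H\"older continuous $L(\cdot,J)$ for each rectangle $J\subset T$. By continuity and Lemma~\ref{L:mom},
\begin{equation}\label{E:approx}
L(x,J)=\lim_{v\downarrow0}\int_J\mathsf p_v(x-X(t))\ud t\qquad\text{a.s.\ and in every }L^p .
\end{equation}

\section{Asymptotic properties of the bracket}\label{S:bracket}

The martingales \eqref{E:mart} at levels $x$ and $y$ have cross variation $A_s(x,y)\ud s$, where
\begin{equation}\label{E:A}
A_s(x,y)=\iint_{T^2}K_s(t-t')\,\nabla\mathsf p_{v_s}(x-X^s(t))\cdot\nabla\mathsf p_{v_s}(y-X^s(t'))\ud t\ud t' .
\end{equation}
In this section we show that $A_s$ is close to the local time multiplied by a deterministic kernel.

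\subsection*{Main results}

Write $\nabla^2$ for the Laplacian on $\R^D$, and define
\[
a_s(x):=-\int K_s(z)\,\nabla^2\mathsf p_{2(v_s+g_s(z))}(x)\ud z,\qquad
\widehat a_s(\xi)=|\xi|^2\int K_s(z)e^{-|\xi|^2(v_s+g_s(z))}\ud z .
\]
Both $K_s$ and $e^{-|\xi|^2g_s}$ are positive definite functions, so $\widehat a_s\ge0$. On the support of $K_s$ we have $v_s+g_s\asymp\delta_s^2$. Therefore
\begin{equation}\label{E:a}
|a_s(x)|\lesssim\delta_s^{2\theta}e^{-c|x|^2/\delta_s^2},\qquad0\le\widehat a_s(\xi)\lesssim\delta_s^Qe^{-c\delta_s^2|\xi|^2}.
\end{equation}
Let $R_s$ be the self-adjoint Hilbert--Schmidt operator on $\mathsf E:=L^2(\R^D)$ with kernel
\[
R_s(x,y):=A_s(x,y)-\sqrt{L_s(x)}\,a_s(x-y)\sqrt{L_s(y)} .
\]

\begin{proposition}\label{P:op}
There is $\eta_4>0$ such that $\big\||R_s|_{\rm op}\big\|_p\lesssim\delta_s^{Q+\eta_4}$ for all $p$ and all $s\ge0$.
\end{proposition}

We deduce this from a law of large numbers near the diagonal.

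\begin{lemma}\label{L:LLN}
There are $\eta_2,\eta_3>0$ such that $\|R_s(x,y)\|_p\lesssim\delta_s^{2\theta+\eta_3}$ for all $p$, whenever $|x-y|\le\delta_s^{1-\eta_2}$.
\end{lemma}

\subsection{Proof of Lemma~\ref{L:LLN}}

Write $\delta=\delta_s$ and $r=r_s$. The quantities $A_s$, $a_s$ and $L_s$ are deterministically bounded by a constant times a fixed power of $1/\delta$. In particular we may assume that $s$ is large. Put
\[
\kappa:=\theta/Q\in(0,\tfrac12),\qquad s':=(1-\kappa)s,\qquad2\eta_2:=\min\{\kappa,\ \kappa(1/\rho-1),\ \eta_1/2\}.
\]

\medskip\noindent\textbf{Step 1: fluctuations given $\F_{s'}$.}
Tile $\R^N$ by cubes $J$ of side $r_{s'}$. Let $A_J$ be the part of \eqref{E:A} with $t\in J$. We bound one gradient by $C\delta^{-1}\mathsf p_{2v_s}$ and the other by $C\delta^{-D-1}$. This gives
\[
|A_J|\lesssim\delta^{2\theta}\int_{J\cap T}\mathsf p_{2v_s}(x-X^s(t))\ud t\lesssim\delta^{2\theta-D}r_{s'}^N=\delta^{3\theta}.
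\]
Hence $\sum_JA_J^2\lesssim\delta^{5\theta}\int_T\mathsf p_{2v_s}(x-X^s(t))\ud t$.

Given $\F_{s'}$, the variable $A_J$ depends only on the noise after time $s'$ within distance $2r_{s'}$ of $J$. So the cubes fall into $6^N$ classes, in each of which the $A_J$ are conditionally independent. Apply symmetrization and Khintchine's inequality conditionally in each class, and then Lemma~\ref{L:mom}:
\begin{equation}\label{E:fluct}
\big\|A_s(x,y)-\E[A_s(x,y)\mid\F_{s'}]\big\|_p\lesssim\Big\|\Big(\sum_JA_J^2\Big)^{1/2}\Big\|_p\lesssim\delta^{5\theta/2}.
\end{equation}

\medskip\noindent\textbf{Step 2: the conditional mean.}
Let $z=t-t'$ with $|z|\le r$. Add independent centered Gaussian vectors with covariance $v_sI$ to $X^s(t)$ and $X^s(t')$. Given $\F_{s'}$, both sums have covariance $v_{s'}I$. Their average and their difference are therefore conditionally independent, with coordinate variances
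\[
w_1=v_{s'}-w_2/4\qquad\text{and}\qquad w_2=2\big(v_s+g_s(z)-g_{s'}(z)\big).
\]
Computing their joint density, we find
\[
\E\big[\mathsf p_{v_s}(x-X^s(t))\,\mathsf p_{v_s}(y-X^s(t'))\mid\F_{s'}\big]=\mathsf p_{w_1}(y_1)\,\mathsf p_{w_2}(y_2),
\]
where
\[
y_1=\tfrac12\big(x+y-X^{s'}(t)-X^{s'}(t')\big),\qquad y_2=x-y-X^{s'}(t)+X^{s'}(t').
\]
Applying $\nabla_x\cdot\nabla_y$ gives
\begin{equation}\label{E:cond}
\E[A_s(x,y)\mid\F_{s'}]=\iint_{T^2}K_s(z)\Big[\tfrac14\nabla^2\mathsf p_{w_1}(y_1)\,\mathsf p_{w_2}(y_2)-\mathsf p_{w_1}(y_1)\,\nabla^2\mathsf p_{w_2}(y_2)\Big]\ud t\ud t' .
\end{equation}

By \eqref{E:V} and \eqref{E:vg}, both $g_{s'}(z)$ and $\E|X^{s'}(t)-X^{s'}(t')|^2$ are $O(\delta^{2+4\eta_2})$. The canonical metric of $X^{s'}$ is at most $C|t-t'|^\rho$ on all of $T$. So Dudley's bound and Borell's inequality show that the event
\[
\Omega_s:=\Big\{\sup_{|t-t'|\le r}|X^{s'}(t)-X^{s'}(t')|\le\delta^{1+\eta_2}\Big\}
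\]
satisfies $\Pro(\Omega_s^c)=O(\delta^m)$ for every $m$. In view of the deterministic bounds, $\Omega_s^c$ is negligible.

On $\Omega_s$ we have
\begin{align*}
w_1&=v_{s'}\big(1+O(\delta^{\eta_2})\big),&y_1&=x-X^{s'}(t)+O(\delta^{\eta_2}\delta_{s'}),\\
w_2&=2(v_s+g_s(z))\big(1+O(\delta^{\eta_2})\big),&y_2&=x-y+O(\delta^{\eta_2}\delta).
\end{align*}
If $|w/v-1|+|e|/\sqrt v\le\eps\le1/10$, the mean value theorem gives
\[
|\partial^{\mathbf j}\mathsf p_w(\cdot+e)-\partial^{\mathbf j}\mathsf p_v|\lesssim\eps\,v^{-|\mathbf j|/2}\mathsf p_{2v}.
\]
Put $q(t):=\mathsf p_{2v_{s'}}(x-X^{s'}(t))$. Since $\delta_{s'}^{-2}\le\delta^{-2+\eta_2}$, the square bracket in \eqref{E:cond} equals
\[
-\mathsf p_{v_{s'}}(x-X^{s'}(t))\,\nabla^2\mathsf p_{2(v_s+g_s(z))}(x-y)+O\big(\delta^{-D-2+\eta_2}\big)\,q(t).
\]
Let $T_r$ be the set of points of $T$ within distance $r$ of $\partial T$. For $t\in T\setminus T_r$, the $t'$-integral covers the support of $K_s$. Thus, on $\Omega_s$,
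\[
\big|\E[A_s(x,y)\mid\F_{s'}]-L_{s'}(x)a_s(x-y)\big|\lesssim\delta^{2\theta}\Big(\delta^{\eta_2}\int_Tq+\int_{T_r}q\Big).
\]
By Lemma~\ref{L:mom}, the right side has $L^p$ norm $\lesssim\delta^{2\theta}(\delta^{\eta_2}+r^{1-D/Q})$.

\medskip\noindent\textbf{Step 3: conclusion.}
By \eqref{E:L}, each of $L_{s'}(x)$, $L_s(x)$ and $L_s(y)$ is within $O(\delta^{\theta'/2})$ of $L(x)$ in every $L^p$. The inequality $|\sqrt a-\sqrt b|\le\sqrt{|a-b|}$ and H\"older's inequality then give
\[
\big\|L_{s'}(x)-\sqrt{L_s(x)L_s(y)}\big\|_p\lesssim\delta^{\theta'/4}.
\]
Together with \eqref{E:a}, \eqref{E:fluct} and Step~2, this proves the lemma. \qed

\subsection{Proof of Proposition~\ref{P:op}}

We first record a crude bound. There are $C_1$, independent of $p$, and $c_p>0$ such that
\begin{equation}\label{E:crude}
\|R_s(x,y)\|_p\lesssim\delta^{-C_1}\min\big\{e^{-c_p|x|^2},\ e^{-c_p|x-y|^2/\delta^2}\big\}.
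\end{equation}
Indeed, the product of gradients in \eqref{E:A} is bounded by $C\delta^{-2D-2}$ times either of
\[
e^{-c|x-X^s(t)|^2}\qquad\text{and}\qquad e^{-c|x-y-X^s(t)+X^s(t')|^2/\delta^2}.
\]
The centered Gaussian vectors $X^s(t)$ and $(X^s(t)-X^s(t'))/\delta$ have bounded variances for $|t-t'|\le r$. This proves \eqref{E:crude} for $A_s$. The second term of $R_s$ is handled by \eqref{E:a} and $\|L_s(x)\|_p\lesssim\delta^{-D}e^{-c_p|x|^2}$.

Take $\eps=\min\{\eta_2,\eta_3/(2D)\}$. Use Lemma~\ref{L:LLN} for $|x-y|\le\delta^{1-\eps}$ and \eqref{E:crude} elsewhere. Since $2\theta+D=Q$,
\begin{equation}\label{E:row}
\sup_x\int\|R_s(x,y)\|_p\ud y\lesssim\delta^{Q+\eta_3/2}.
\end{equation}
For an integer $n\ge1$, H\"older's inequality gives
\[
\E|R_s|_{\rm op}^{2n}\le\E\operatorname{tr}R_s^{2n}\le\int\|R_s(x_1,x_{2n})\|_{2n}\prod_{i=1}^{2n-1}\|R_s(x_i,x_{i+1})\|_{2n}\ud x_1\cdots\mathrm dx_{2n}.
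\]
Bound the first factor by a constant times $\delta^{-C_1}e^{-c|x_1|^2}$, and integrate $x_{2n},\dots,x_2$ in turn using \eqref{E:row}. The result is $\lesssim\delta^{(2n-1)(Q+\eta_3/2)-C_1}$. For all large $n$ this is at most $\delta^{2n(Q+\eta_3/4)}$. So the proposition holds with $\eta_4=\eta_3/4$. \qed

\section{The Ray--Knight theorem}\label{S:RK}

\subsection{Construction of $Z$}

Let $\Lambda_s$ be the Fourier multiplier on $\mathsf E$ with symbol $\sqrt{\widehat a_s}$. Define bounded operators $\Gamma_s:\mathsf E\to\mathsf F$ and $G_s:\mathsf E\to\mathsf E$ by
\[
\Gamma_s\psi:=\int\psi(x)\Gamma_s(x)\ud x,\qquad G_s\psi:=\Lambda_s\big(\sqrt{L_s}\,\psi\big).
\]
Then $\Gamma_s^*\Gamma_s-G_s^*G_s=R_s$. Write the polar decompositions as $\Gamma_s=U_sP_s$ and $G_s=U_s'P_s'$. Since $P_s^2\le P_s'^2+|R_s|_{\rm op}$, operator monotonicity of the square root gives $P_s\le P_s'+|R_s|_{\rm op}^{1/2}$. By symmetry,
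\[
|P_s-P_s'|_{\rm op}\le|R_s|_{\rm op}^{1/2}.
\]
The operator $O_s:=U_sU_s'^*$ is a contraction from $\mathsf E$ to $\mathsf F$. Hence
\[
\mathcal I_s\psi:=\big(O_s\psi,\ (1-O_s^*O_s)^{1/2}\psi\big)
\]
is an isometry from $\mathsf E$ into $\mathsf F\oplus\mathsf E$. These operators are strongly predictable, because $U_s$ is the strong limit of $\Gamma_s(\Gamma_s^*\Gamma_s+1/j)^{-1/2}$, and similarly for $U_s'$.

We have $\langle\Gamma_s\psi,O_sG_s\psi\rangle=\langle U_s^*\Gamma_s\psi,U_s'^*G_s\psi\rangle=\langle P_s\psi,P_s'\psi\rangle$. Expanding the square therefore gives
\begin{equation}\label{E:couple}
\big|(\Gamma_s\psi,0)-\mathcal I_sG_s\psi\big|=|(P_s-P_s')\psi|\le|R_s|_{\rm op}^{1/2}|\psi| .
\end{equation}

Add to the filtration an independent cylindrical Brownian motion $W'$ on $\mathsf E$, and set
\[
\widetilde W_s(\psi):=\int_0^s\big\langle\mathcal I_a\psi,\mathrm d(W,W')_a\big\rangle .
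\]
By L\'evy's characterization, $\widetilde W$ is a cylindrical Brownian motion on $\mathsf E$. For predictable $\Phi$ we have $\int\langle\Phi_s,\mathrm d\widetilde W_s\rangle=\int\langle\mathcal I_s\Phi_s,\mathrm d(W,W')_s\rangle$.

Let $\Lambda_s(x)\in\mathsf E$ have Fourier transform $e^{-i\xi\cdot x}\sqrt{\widehat a_s(\xi)}$, so that $\Lambda_s\psi=\int\psi(x)\Lambda_s(x)\ud x$. By \eqref{E:a},
\begin{equation}\label{E:Lambda}
|\partial^{\mathbf j}\Lambda_s(x)|\lesssim\delta_s^{\theta-|\mathbf j|},\qquad|\Lambda_s|_{\rm op}\lesssim\delta_s^{Q/2}.
\end{equation}
Define
\[
Z^0(x):=\int_0^\infty\langle\Lambda_s(x),\mathrm d\widetilde W_s\rangle .
\]
The integrand is deterministic, so $Z^0$ is a stationary Gaussian field. Its spectral density is $(2\pi)^{-D}F_0$, where $F_0=\int_0^\infty\widehat a_s\ud s$. Since $\partial_s(v_s+g_s(z))=-K_s(z)$, the integral in $s$ can be evaluated:
\[
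F_0(\xi)=\int_{|z|\le1}\Big(e^{-|\xi|^2g_\infty(z)}-e^{-|\xi|^2v_0}\Big)\ud z=c_*|\xi|^{-Q}\big(1+O(|\xi|^{-\eta_1})\big)\quad\text{as }|\xi|\to\infty .
\]
The last step uses \eqref{E:vg} and the change of variables $z\mapsto|\xi|^{-1/\rho}z$.

After a further extension, $Z^0$ is the image of a white noise on $\R^D$ under the multiplier $\sqrt{F_0}$. Let $Z$ be the image of the same noise under $\sqrt{c_*}(1+|\xi|^2)^{-Q/4}$. Then $Z$ has covariance \eqref{E:Z}, and the spectral density of $Z-Z^0$ is $O((1+|\xi|)^{-Q-2\eta_1})$. Hence, for $n>\theta$, $|h|\le1$ and some $\eta_5>0$,
\begin{equation}\label{E:ZZ}
\|\Delta_h^nZ(x)\|_p\lesssim|h|^\theta,\qquad\|\Delta_h^n(Z-Z^0)(x)\|_p\lesssim|h|^{\theta+\eta_5}.
\end{equation}

\subsection{Proof of part (i) of Theorem~\ref{T:RK}}

Fix $n>\theta$. Let $x\in\R^d$ and $\eps:=|h|\in(0,1]$. We write $\Xi\approx\Xi'$ if there is $\eta>0$ such that $\|\Xi-\Xi'\|_p\lesssim\eps^{\theta+\eta}$ for every $p$, uniformly in $x$ and $h$. We first show that
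\begin{equation}\label{E:Lp}
\Delta_h^nL(x)\approx\sqrt{L(x)}\,\Delta_h^nZ(x).
\end{equation}
Let $b\in(0,1/2)$ be a small constant, and consider the window of scales
\[
I=[s_-,s_+]:=\{s:\eps^{1+b}\le\delta_s\le\eps^{1-b}\}.
\]
Its length is $2b\log(1/\eps)$.

\medskip\noindent\textbf{Step 1: restriction to the window.}
By \eqref{E:Gamma} and \eqref{E:Lambda}, both $\|\Delta_h^n\Gamma_s(x)\|_p$ and $|\Delta_h^n\Lambda_s(x)|$ are $\lesssim\delta_s^\theta(1\wedge(\eps/\delta_s))^n$. By \eqref{E:BDG}, the scales outside $I$ contribute $O(\eps^{\theta+b\theta}+\eps^{\theta+b(n-\theta)})$ to $\Delta_h^nL(x)$ and to $\Delta_h^nZ^0(x)$. Also $\Delta_h^nL_0=O(\eps^n)$.

\medskip\noindent\textbf{Step 2: mollification.}
Let $\chi$ be the uniform probability density on the centered ball of radius $\eps':=\eps^{1+(\theta+2)b}$, and let
\[
\psi:=\sum_{j=0}^n(-1)^{n-j}\binom nj\chi(\cdot-x-jh).
\]
For $s\in I$, the bounds on first derivatives give
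\[
\|\Gamma_s\psi-\Delta_h^n\Gamma_s(x)\|_p+|\Lambda_s\psi-\Delta_h^n\Lambda_s(x)|\lesssim\eps'\delta_s^{\theta-1}\le\eps^{\theta+b}.
\]
Together with Step~1 and \eqref{E:ZZ}, this shows that
\begin{equation}\label{E:window}
\Delta_h^nL(x)\approx\int_I\langle\Gamma_s\psi,\mathrm dW_s\rangle,\qquad
\Delta_h^nZ(x)\approx\int_I\langle\Lambda_s\psi,\mathrm d\widetilde W_s\rangle .
\end{equation}
Since $|\psi|\lesssim\eps'^{-D/2}$, we also have, with $C_2:=(Q+D(\theta+2))/2$,
\begin{equation}\label{E:psi}
\delta_s^{Q/2}|\psi|\lesssim\eps^{\theta-C_2b}\qquad\text{for }s\in I .
\end{equation}

\medskip\noindent\textbf{Step 3: the coupling.}
By \eqref{E:couple}, Proposition~\ref{P:op} and \eqref{E:psi}, for $s\in I$,
\[
\|(\Gamma_s\psi,0)-\mathcal I_sG_s\psi\|_p\lesssim\eps^{\theta-C_2b+\eta_4/4}.
\]
For $s\in I$ and $y\in\supp\psi$, \eqref{E:L} gives $\|\sqrt{L_s(y)}-\sqrt{L_{s_-}(x)}\|_p\lesssim\eps^{\theta'/4}$. By Minkowski's inequality, \eqref{E:Lambda} and \eqref{E:psi},
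\[
\big\|G_s\psi-\sqrt{L_{s_-}(x)}\,\Lambda_s\psi\big\|_p\lesssim\eps^{\theta-C_2b+\theta'/4}.
\]
Choose $b$ with $C_2b<\min\{\eta_4,\theta'\}/4$. Since $L_{s_-}(x)$ is $\F_{s_-}$-measurable, \eqref{E:BDG} yields
\[
\int_I\langle\Gamma_s\psi,\mathrm dW_s\rangle\approx\int_I\langle G_s\psi,\mathrm d\widetilde W_s\rangle\approx\sqrt{L_{s_-}(x)}\int_I\langle\Lambda_s\psi,\mathrm d\widetilde W_s\rangle .
\]
By \eqref{E:window} and H\"older's inequality, $\Delta_h^nL(x)\approx\sqrt{L_{s_-}(x)}\,\Delta_h^nZ(x)$. By \eqref{E:L} and \eqref{E:ZZ} we may replace $L_{s_-}(x)$ by $L(x)$. This proves \eqref{E:Lp}, say with exponent $\theta+2\eta$.

\medskip\noindent\textbf{Step 4: uniformity.}
The difference of the two sides of \eqref{E:Lp} is a.s.\ locally H\"older in $(x,h)$, with a nonrandom exponent $\eta_6$. Fix a ball of levels $x$, and $m$ with $m\eta_6>\theta+\eta$. For $2^{-j-1}\le|h|\le2^{-j}$ take a net of pairs $(x,h)$ with mesh $2^{-jm}$ and $O(2^{2Djm})$ points. By Markov's inequality, the difference exceeds $2^{-j(\theta+\eta)}$ somewhere on the net with probability $O(2^{2Djm-jp\eta})$. This is summable for large $p$. The Borel--Cantelli lemma and H\"older continuity give \eqref{E:main} on the ball. Since $L$ has compact support, the numerator in \eqref{E:main} vanishes for large $|x|$. \qed

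\subsection{Proof of part (ii) of Theorem~\ref{T:RK}}

Let $n=\lfloor\theta\rfloor+1$. We use the classical characterization of H\"older spaces: for noninteger $a\in(0,n)$, a continuous function is locally in $C^a$ if and only if its $n$th differences are $O(|h|^a)$ locally uniformly. By part~(i), $L\in C^a$ for every noninteger $a<\theta$.

Write $L(x+e)=\Pi_x(e)+\varrho_x(e)$, where $\Pi_x$ is the Taylor polynomial of degree $\lfloor a\rfloor$ and $\varrho_x(e)=O(|e|^a)$. Locally uniformly for $x\in\{L>0\}$,
\[
2\sqrt{L(x+e)}=2\sqrt{\Pi_x(e)}+\frac{\varrho_x(e)}{\sqrt{L(x)}}+O\big(|e|^{a+1}+|e|^{2a}\big).
\]
The function $\sqrt{\Pi_x}$ is smooth near $0$, and $\Delta_h^n\varrho_x(0)=\Delta_h^nL(x)$. Taking $n$th differences at $e=0$ and using part~(i), we obtain
\[
\Delta_h^n(2\sqrt L-Z)(x)=O\big(|h|^n+|h|^{\theta+\eta}+|h|^{a+1}+|h|^{2a}\big).
\]
All four exponents exceed $\theta$ when $a$ is close to $\theta$. \qed

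\section{Levels without local time}\label{S:level}

In this section we prove Theorem~\ref{T:level}. Next to the first point where the field nearly reaches a level, it has many conditionally independent chances to accumulate local time. Failing in $M$ separate places is so unlikely that a union bound over the levels applies.

Throughout this section, $s(k)$ is defined by $r_{s(k)}=10^{-k}$, and we abbreviate $r_k=10^{-k}$ and $\delta_k=r_k^\rho$. For $t\in T$, let $J_k(t)$ be the closed cube of side $r_k$ centered at $t+(4r_k,0,\dots,0)$. When $J_k(t)\subset T$, put
\[
\omega_k(t):=\delta_k^{-1}\sup_{t'\in J_k(t)}|X^{s(k)}(t')-X(t)| .
\]

\begin{lemma}\label{L:good}
There is $K$ such that, for all $n\ge1$ and all $t$ for which $\omega_{n+1}(t),\dots,\omega_{2n}(t)$ are defined,
\[
\Pro\big\{\#\{k\in(n,2n]:\omega_k(t)\le K\}<n/2\big\}\le10^{-4Nn}.
\]
\end{lemma}

\begin{proof}
For $j\ge0$ let $Y_j=Y^{s(j+1)}-Y^{s(j)}$ and
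\[
\Theta_j:=\delta_j^{-1}\Big(|Y_j(t)|+r_j\sup_{|t'-t|\le(4+N)r_j}|\nabla Y_j(t')|\Big).
\]
These variables are independent. They have uniform Gaussian tails, because the covariances of $\delta_j^{-1}Y_j(t+r_j\cdot)$ have derivatives of each order bounded uniformly in $j$.

Fix $\rho'\in(\rho,\rho+\rho\eta_1/2)$. By \eqref{E:V} and Fernique's theorem, the $\rho'$-H\"older seminorm $[V]$ has Gaussian tails. We have
\[
X^{s(k)}(t')-X(t)=V(t')-V(t)+\sum_{j<k}\big(Y_j(t')-Y_j(t)\big)-\sum_{j\ge k}Y_j(t).
\]
With $c=\rho\wedge(1-\rho)$, it follows that $\omega_k(t)\lesssim r_k^{\rho'-\rho}[V]+\sum_j10^{-c|j-k|}\Theta_j$. Hence
\[
\sum_{n<k\le2n}\omega_k(t)\le C[V]+\sum_jc_j\Theta_j,\qquad0\le c_j\le C,\quad\sum_jc_j\le Cn .
\]
By Jensen's inequality, $\E e^{c_j\Theta_j}\le e^{C'c_j}$. By independence, $\E\exp\sum_k\omega_k(t)\le e^{C''n}$. On the event in the lemma the sum exceeds $Kn/2$, so Markov's inequality finishes the proof.
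\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:level}]
Call $k\in(n,2n]$ \emph{good for $t$} if $\omega_k(t)\le K$. Fix disjoint closed rational cubes $T_1,\dots,T_M\subset T$ and closed rational cubes $T_i'\subset T_i^\circ$. There are countably many such families, and $L(x,J)$ is monotone in $J$ for all $x$ by continuity. So it suffices to find $M$, independent of the cubes, such that a.s.\ no $x$ satisfies
\begin{equation}\label{E:bad}
x\in X(T_i')\quad\text{and}\quad L(x,T_i)=0\qquad\text{for all }i\le M .
\end{equation}

\medskip\noindent\textbf{Step 1: conditional independence.}
Let $n$ be so large that the $r_k$-neighborhood of $J_k(t)$ lies in $T_i$ for all $t\in T_i'$ and $k>n$. Take a grid of mesh $r_{3n}$ in each $T_i'$, ordered lexicographically. Fix a level $x$. Let $\tau_i$ be the first grid point $t\in T_i'$ with $|X(t)-x|\le\delta_{2n}$, if there is one.

Fix grid points $t^i\in T_i'$. For $n<k\le2n$ write $J_{i,k}=J_k(t^i)$ and
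\[
\mathcal R_{i,k}:=\{(s,w):s>s(k),\ \operatorname{dist}(w,J_{i,k})<r_k/2\}.
\]
The noise in $\mathcal R_{i,k}$ determines $X-X^{s(k)}$ on $J_{i,k}$. It affects $X$ only at points of $T_i$ whose first coordinate lies in $t^i_1+(\frac52r_k,\frac{11}2r_k)$. These sets of points are pairwise disjoint, and so are the regions $\mathcal R_{i,k}$.

Let $\mathcal G$ be generated by $V$ and the noise outside $\bigcup_{i,k}\mathcal R_{i,k}$. The event $\{\tau_i=t^i\text{ for all }i\}$, the values $X(t^i)$, and the restriction of $X^{s(k)}$ to $J_{i,k}$ are all $\mathcal G$-measurable. Given $\mathcal G$, the variables $L(x,J_{i,k})$ are independent.

\medskip\noindent\textbf{Step 2: one level.}
Suppose that $\tau_i=t^i$ and that $k$ is good for $t^i$. Then $|X^{s(k)}-x|\le(K+1)\delta_k$ on $J_{i,k}$. By \eqref{E:approx},
\[
\E[L(x,J_{i,k})\mid\mathcal G]=\int_{J_{i,k}}\mathsf p_{v_{s(k)}}(x-X^{s(k)}(t))\ud t\ge2c_1\delta_k^{2\theta}.
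\]
By the argument for \eqref{E:SLND}, the joint density of $X-X^{s(k)}$ at two points $t,t'\in J_{i,k}$ is $\lesssim\delta_k^{-D}|t-t'|^{-\rho D}$. Hence $\E[L(x,J_{i,k})^2\mid\mathcal G]\lesssim\delta_k^{4\theta}$. The Paley--Zygmund inequality gives
\[
\Pro\big\{L(x,J_{i,k})>c_1\delta_k^{2\theta}\mid\mathcal G\big\}\ge p_0 ,
\]
where $c_1,p_0>0$ depend only on the law of $X$.

Let $\mathcal B_n(x)$ be the event that, for every $i$, the point $\tau_i$ exists, has at least $n/2$ good indices, and $L(x,T_i)\le c_1\delta_{2n}^{2\theta}$. Step~1 gives
\[
\Pro\{\mathcal B_n(x),\ \tau_i=t^i\text{ for all }i\}\le(1-p_0)^{Mn/2}\,\Pro\{\tau_i=t^i\text{ for all }i\}.
\]
Summing over $(t^i)$, we get $\Pro(\mathcal B_n(x))\le(1-p_0)^{Mn/2}$.

\medskip\noindent\textbf{Step 3: all levels.}
Choose $m>\max\{2\rho,8\rho\theta/\theta'\}$, and then $M$ with $10^{mD}(1-p_0)^{M/2}<1$. Fix a ball in $\R^D$. By Step~2, Lemma~\ref{L:good} and the Borel--Cantelli lemma, the following hold a.s.\ for all large $n$:
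\begin{itemize}
\item no $\mathcal B_n(x')$ occurs with $x'\in10^{-mn}\mathbb Z^D$ in the ball;
\item each of the $O(10^{3Nn})$ grid points has at least $n/2$ good indices.
\end{itemize}
Suppose that an interior point $x$ of the ball satisfies \eqref{E:bad}. Let $x'$ be a nearest point of $10^{-mn}\mathbb Z^D$. Since $X$ is H\"older of order $3\rho/4$ and $m>2\rho$, all the $\tau_i$ exist for the level $x'$ when $n$ is large. Moreover, $L(x',T_i)=O(10^{-mn\theta'/2})=o(\delta_{2n}^{2\theta})$. So $\mathcal B_n(x')$ occurs for all large $n$, a contradiction.
\end{proof}

\section{Positivity and points of increase}\label{S:inc}

In this section $D=1$. Since $L$ is continuous and vanishes outside the range, $\{L>0\}\subset\mathcal O$. We begin with a reduction for the case $N=1$.

\begin{lemma}\label{L:equiv}
Let $N=1$. Two processes on $T$ that satisfy Hypothesis~\ref{H} and \eqref{E:strong}, with the same $\rho$ and $c_0$, have equivalent laws.
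\end{lemma}

\begin{proof}
Let $\mathcal H$ be the space of real distributions in $H^{-\rho-1/2}$ supported in $T$. Equip it with the squared norm $c_0\int|\widehat\mu|^2(1\wedge|\zeta|^{-1-2\rho})\ud\zeta$. By \eqref{E:strong}, each of the two forms $\cE$ differs from this squared norm by a form with a smooth kernel. Such a form is of trace class on $\mathcal H$, as one sees by expanding the kernel in a Fourier series on a larger square.

Each $\cE$ is thus a strictly positive compact perturbation of the squared norm, and so it is equivalent to it. The difference of the two forms is Hilbert--Schmidt. These are the conditions of the Feldman--H\'ajek theorem.
\end{proof}

We may translate $T$ into $(0,\infty)$ and multiply $X$ by a constant. By Proposition~\ref{P:ex}, each assertion in parts (ii) and (iii) may then be proved either for fBm or for the Riemann--Liouville process.

\subsection{Proof of parts (i) and (ii) of Theorem~\ref{T:inc}}

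Suppose that $x\in\mathcal O$ and $L(x)=0$. The function $X-x$ takes both signs in $T^\circ$, and by Theorem~\ref{T:level} it has finitely many zeros there. If $N\ge2$ this is impossible, because $T^\circ$ minus a finite set is connected. This proves (i).

If $N=1$, one of these zeros is a point of increase of $X$ or of $-X$. So it remains to show that fBm has no point of increase when $\rho\le1/2$. For $\rho=1/2$ this is the theorem of \cite{DEK}. Let $\rho<1/2$. Molchan \cite{Mol} proved that
\[
\Pro\Big\{\max_{[0,1]}X\le\eps\Big\}=\eps^{(1-\rho)/\rho+o(1)}\qquad\text{as }\eps\to0 .
\]
Choose $\rho'<\rho$ with $2\rho'(1-\rho)/\rho>1$, and fix $a>0$. Suppose that some point of $T$ is a point of increase on its $2a$-neighborhood. By H\"older continuity, for all small $r$ a nearest point $t\in r\mathbb Z$ satisfies
\begin{equation}\label{E:appinc}
X(t-w)-X(t)\le r^{\rho'}\quad\text{and}\quad X(t)-X(t+w)\le r^{\rho'}\qquad\text{for all }w\in[0,a].
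\end{equation}
The two processes in \eqref{E:appinc} are fBms. Their cross covariance is $\frac12((w+w')^{2\rho}-w^{2\rho}-w'^{2\rho})\le0$. By Slepian's inequality, the probability of \eqref{E:appinc} is at most the product of the two separate probabilities. This product is $r^{2\rho'(1-\rho)/\rho+o(1)}=o(r)$. There are $O(1/r)$ choices of $t$. Letting $r\to0$, and then $a\to0$ along a sequence, proves (ii). \qed

\subsection{Proof of part (iii) of Theorem~\ref{T:inc}}

Let $T=[t_1,t_2]\subset(0,\infty)$ and $a:=\rho-1/2\in(0,1/2)$. Let $B$ be a Brownian motion. Take $X=I^a_tB$, which is a multiple of the Riemann--Liouville process, and set $X=0$ on $(-\infty,0]$.

\medskip\noindent\textbf{Step 1: a maximum principle.}
The process $X$ is H\"older of some order greater than $a$. So Marchaud's inversion formula \cite[\S13]{SKM} holds for every $t>0$:
\[
c_aB(t)=\int_{-\infty}^t\frac{X(t)-X(w)}{(t-w)^{1+a}}\ud w,\qquad c_a=\frac{\Gamma(1-a)}a .
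\]
We claim that if $t\in T^\circ$ satisfies
\begin{equation}\label{E:record}
X(t)=\max_{[0,t]}X\qquad\text{and}\qquad B(t)=\min_{[t,t_2]}B,
\end{equation}
then $X(t)=\min_{[t,t_2]}X$. Otherwise this minimum is attained at some $t'>t$ with $X(t')<X(t)$. In the formula for $B(t')$, the integral over $[t,t']$ is nonpositive. Hence
\[
c_aB(t')<\int_{-\infty}^t\frac{X(t)-X(w)}{(t'-w)^{1+a}}\ud w\le\int_{-\infty}^t\frac{X(t)-X(w)}{(t-w)^{1+a}}\ud w=c_aB(t),
\]
which contradicts \eqref{E:record}.

\medskip\noindent\textbf{Step 2: times satisfying \eqref{E:record} exist with positive probability.}
Fix $\rho'\in(1/2,\rho)$ and a nondegenerate compact interval $T'\subset T^\circ$. Let $X^*(t)=\max_{[0,t]}X$. Let $\tau$ be the first time at which the $\rho'$-H\"older seminorm of $X$ on $[0,t]$ exceeds a constant $K$. Let $\mu$ be the restriction to $T'$ of the measure $\mathrm dX^*(t\wedge\tau)$.

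This measure is adapted, is supported in $\{X=X^*\}$, and satisfies $\mu([t,t'])\le K(t'-t)^{\rho'}$. By self-similarity $\E X^*(t)$ is strictly increasing. So $\E\mu(T')>0$ if $K$ is large.

For small $\eps>0$ define
\[
\varsigma_t:=\inf\{w>t:B(w)\le B(t)-\eps\},\qquad\Xi_\eps:=\eps^{-1}\int\mathbf 1_{\{\varsigma_t>t_2\}}\,\mu(\mathrm dt).
\]
The reflection principle gives $\Pro\{\varsigma_t>t+w\}\asymp1\wedge(\eps/\sqrt w)$. By the strong Markov property and optional projection, a bounded functional of $B(t+\cdot)-B(t)$ may be replaced by its mean in the expected integral against an adapted continuous measure. Thus $\E\Xi_\eps\gtrsim1$. Applying this rule first at $t'$ and then at $t$, we also get
\begin{align*}
\E\Xi_\eps^2&\le2\eps^{-2}\,\E\iint_{t<t'}\mathbf 1_{\{\varsigma_t>t'\}}\mathbf 1_{\{\varsigma_{t'}>t_2\}}\,\mu(\mathrm dt)\mu(\mathrm dt')
\lesssim\eps^{-1}\,\E\int\mu([t,\varsigma_t])\,\mu(\mathrm dt)\\
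&\lesssim\eps^{-1}\,\E\int\big((\varsigma_t-t)\wedge t_2\big)^{\rho'}\mu(\mathrm dt)
\lesssim\int_0^{t_2}w^{\rho'-3/2}\ud w<\infty .
\end{align*}
The last integral converges because $\rho'>1/2$. Hence $\Pro\{\Xi_\eps>0\}\ge c>0$ for all small $\eps$. The compact sets
\[
\{t\in\supp\mu:B\ge B(t)-\eps\text{ on }[t,t_2]\}
\]
decrease as $\eps\downarrow0$, and each is nonempty with probability at least $c$. So is their intersection, and its points satisfy \eqref{E:record}.

\medskip\noindent\textbf{Step 3: conclusion.}
By Steps 1 and 2, with positive probability there is $t\in T^\circ$ such that
\begin{equation}\label{E:global}
\max_{[t_1,t]}X=X(t)=\min_{[t,t_2]}X .
\end{equation}
By Lemma~\ref{L:equiv}, the same holds for fBm. From now on $X$ is fBm.

On this event let $x=X(t)$. Since $X$ is constant on no interval, $x\in\mathcal O$. The local time of fBm is jointly continuous in level and time \cite{Ber}. Now $L(\cdot,[t_1,t])$ vanishes above $x$, and $L(\cdot,[t,t_2])$ vanishes below $x$. By continuity, $L(x)=0$.

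Finally, by scaling, the probability that $X$ has a point of increase in $(0,\eps)$ does not depend on $\eps$. It is positive by \eqref{E:global}. The intersection of these events over $\eps>0$ has the same probability and is invariant under scaling. The stationary Gaussian process $e^{-\rho w}X(e^w)$ has covariance tending to zero, so it is ergodic. The probability is therefore $1$. By stationarity of increments, every rational interval contains a point of increase. \qed

\section{Proofs of corollaries}\label{S:cor}

Let $\theta<1$. Use the white noise that defines $Z$ in the harmonizable representation of a standard fBm $B_\theta$ of index $\theta$ on $\R^D$. Since
\[
(1+|\xi|^2)^{-Q/4}-|\xi|^{-Q/2}=O(|\xi|^{-Q/2-2})\qquad\text{as }|\xi|\to\infty,
\]
the field $Z-\sigma_*B_\theta$ is $C^1$. Theorem~\ref{T:RK} with $n=1$ gives, for some $\eta>0$, a.s.\ and uniformly in $x$,
\begin{equation}\label{E:lin}
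\Delta_hL(x)=\sigma_*\sqrt{L(x)}\,\Delta_hB_\theta(x)+O(|h|^{\theta+\eta}).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{C:MC}]
On every rational cube, a.s., the limit in the corollary with $B_\theta$ in place of $L$ equals $1$. This is the uniform modulus of continuity of fBm; see \cite{BJR}. For the upper bound, cover the support of $L$ by the interiors of finitely many rational cubes and use \eqref{E:lin}. For the lower bound, use \eqref{E:lin} on small rational cubes around a point where the continuous function $L$ is maximal.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:LIL}]
With $B_\theta$ in place of $L$, the two limits are a.s.\ equal to $1$ (see \cite{BJR}) and to $\kappa_{\theta,D}$ (see \cite{Xiao,LX}). The error in \eqref{E:lin} is negligible under both normalizations.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:var}]
Let $J$ be a dyadic interval. The sum of $|\Delta_{2^{-j}}B_\theta(k2^{-j})|^{1/\theta}$ over the mesh intervals in $J$ has mean $|J|\,\E|\mathcal N|^{1/\theta}$. Its variance decays geometrically in $j$, because the correlations of fractional Gaussian noise decay like a power. So the sum converges a.s. Approximating the continuous, compactly supported function $L^{1/(2\theta)}$ by step functions gives the corollary for the main term of \eqref{E:lin}. The error term has $O(2^j)$ nonzero entries, so its $\ell^{1/\theta}$ norm is $O(2^{-j\eta})$. Minkowski's inequality completes the proof.
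\end{proof}

\appendix
\section{Appendix: Proof of Proposition~\ref{P:ex}}\label{A:ex}

In each case the covariance formula in Hypothesis~\ref{H}(i) will hold on a neighborhood of $T$. To check (ii), suppose that $\cE(\mu)\le0$, and let $\mu_\eps$ be mollifications of $\mu$. Then $\int|\widehat\mu|^2f<\infty$, and by dominated convergence
\begin{equation}\label{E:null}
\Var\int X_1(t)\mu_\eps(t)\ud t=\cE(\mu_\eps)\longrightarrow\cE(\mu)=0 .
\end{equation}
We must deduce that $\mu=0$.

\subsection{Fractional Brownian motion}

Choose $c_0$ so that $|z|^{2\rho}=2c_0\int(1-\cos\zeta\cdot z)|\zeta|^{-N-2\rho}\ud\zeta$. The part $|\zeta|<1$ of this integral is smooth in $z$, and $|t|^{2\rho}$ is smooth near $T$. So (i) and \eqref{E:strong} hold with $f=c_0|\zeta|^{-N-2\rho}\mathbf 1_{\{|\zeta|\ge1\}}$.

The variance in \eqref{E:null} equals $c_0\int|\widehat\mu_\eps(\zeta)-\widehat\mu_\eps(0)|^2|\zeta|^{-N-2\rho}\ud\zeta$. By Fatou's lemma, $\widehat\mu$ is constant. Since $0\notin T$, this forces $\mu=0$.

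\subsection{The spatial process}

For $\xi\in\R^d$ put $\lambda=\nu|\xi|^\alpha/2$ and
\[
e_\lambda(t):=t^{\beta+\gamma-1}E_{\beta,\beta+\gamma}(-\lambda t^\beta)\,\mathbf 1_{\{t>0\}},
\]
where $E_{\beta,\beta+\gamma}$ is the Mittag--Leffler function. By the mild formulation of \eqref{E:fde} in \cite{CLX},
\[
\E[u(t,x)u(t',x')]=\int_{\R^d}|\xi|^{\ell-d}e^{i\xi\cdot(x-x')}\big\langle e_\lambda(t-\cdot)\mathbf 1_{\R_+},\,e_\lambda(t'-\cdot)\mathbf 1_{\R_+}\big\rangle_H\ud\xi .
\]
Here $|g|_H^2=\int|\tau|^{1-2H}|\widehat g(\tau)|^2\ud\tau$. Up to a constant, this inner product has kernel $|w-w'|^{2H-2}$ if $H>1/2$, and it is that of $L^2$ if $H=1/2$. By the Hardy--Littlewood--Sobolev inequality, $|g|_H\lesssim|g|_{L^{1/H}}$.

We use the following standard facts, valid for $\beta<2$; see \cite[Chapter~1]{Pod} and \cite[Section~2]{CLX}. For $m\ge0$ and $t>0$,
\begin{equation}\label{E:ML}
|\partial_t^me_\lambda(t)|\lesssim\frac{t^{\beta+\gamma-1-m}}{1+\lambda t^\beta},\qquad
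e_1(t)=\frac{t^{\gamma-1}}{\Gamma(\gamma)}+O\big(t^{\gamma-1}(1\wedge t^{-\beta})\big).
\end{equation}
The Laplace transform of $e_\lambda$ is $z^{-\gamma}/(z^\beta+\lambda)$ for $\operatorname{Re}z>0$.

The field $u(t_0,\cdot)$ is stationary, so we take $S=0$. By scaling, its spectral density is
\[
f(\xi)=|\xi|^{\ell-d}\,\lambda^{-2(\beta+\gamma+H-1)/\beta}\,\big|e_1\mathbf 1_{(0,R)}\big|_H^2,\qquad R=t_0\lambda^{1/\beta}.
\]
Since $\rho_{\rm t}>0$, we have $\beta+\gamma+H>1$, and so $e_1\in L^{1/H}_{\rm loc}$.

\medskip\noindent\textbf{Case 1 ($\gamma+H<1$).} By \eqref{E:ML}, $|e_1\mathbf 1_{(0,R)}|_H=|e_1|_H+O(R^{\gamma+H-1})$, with $0<|e_1|_H<\infty$. This gives (i) with index $\alpha\rho_{\rm t}/\beta=\rho_{\rm x}$.

\medskip\noindent\textbf{Case 2 ($\gamma+H>1$).} Here $\gamma>0$, and the error term in \eqref{E:ML} is $O(t^{\gamma-1-\eta})$ for small $\eta>0$. So $|e_1\mathbf 1_{(0,R)}|_H=cR^{\gamma+H-1}(1+O(R^{-\eta}))$ with $c>0$. This gives (i) with index $\alpha-\ell/2=\rho_{\rm x}$.

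\medskip
In both cases, $\cE(\mu)=0$ forces the entire function $\widehat\mu$ to vanish for large real $\xi$. Hence $\mu=0$.

\subsection{The temporal process and the Riemann--Liouville process}

Let $T=[t_1,t_2]$. Take a smooth $\chi$ equal to $1$ on $(-\infty,t_1/4]$ and to $0$ on $[t_1/2,\infty)$. Split $e_\lambda$ into $e^\flat=\chi e_\lambda$ and $e^\sharp=(1-\chi)e_\lambda$, and split $u(\cdot,x_0)=u^\flat+u^\sharp$ accordingly.

By \eqref{E:ML}, every derivative of $e^\sharp$ is $O((1+\lambda)^{-1})$ on bounded intervals. Moreover, for $m>\beta+\gamma$,
\[
|\partial_t^me^\sharp|_{L^1}\lesssim\frac1{1+\lambda},\qquad|e^\flat|_{L^1}\lesssim\frac{\log(2+\lambda)}{1+\lambda}.
\]
Since $0<\ell<2\alpha$,
\begin{equation}\label{E:int}
\int_{\R^d}|\xi|^{\ell-d}\,\frac{\log(2+\lambda)}{(1+\lambda)^2}\ud\xi<\infty .
\end{equation}

\medskip\noindent\textbf{The smooth part.}
By these bounds $u^\sharp$ is smooth in mean square, so its covariance is smooth. For $t,t'$ near $T$,
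\[
\E[u^\flat(t)u^\sharp(t')]=c\int_{\R^d}|\xi|^{\ell-d}\int_0^{t_1/2}e^\flat(w)\,\Psi_\lambda(t-w,t')\ud w\ud\xi .
\]
Here $\Psi_\lambda(a,t')=e^\sharp(t'-a)$ if $H=1/2$, and
\[
\Psi_\lambda(a,t')=\int_{-a}^\infty|w|^{2H-2}e^\sharp(t'-a-w)\ud w\qquad\text{if }H>1/2 .
\]
On compact subsets of $\{a>0\}$, the function $\Psi_\lambda$ is smooth and every derivative is $O((1+\lambda)^{-1})$. By \eqref{E:int}, the cross covariance is smooth as well.

\medskip\noindent\textbf{The stationary part.}
For $t>t_1/2$, the process $u^\flat$ is stationary with spectral density
\[
f(\tau)=|\tau|^{1-2H}\int_{\R^d}|\xi|^{\ell-d}\,|\widehat{e^\flat}(\tau)|^2\ud\xi .
\]
Integrate by parts $m$ times in the Laplace transform of $e^\sharp$ and let $z\to i\tau$. For all large $m$ this gives
\[
\widehat{e^\flat}(\tau)=\frac{(i\tau)^{-\gamma}}{(i\tau)^\beta+\lambda}+O\Big(\frac{|\tau|^{-m}}{1+\lambda}\Big).
\]
Since $\beta<2$, we have $|(i\tau)^\beta+\lambda|\asymp|\tau|^\beta+\lambda$. By scaling in $\xi$, the main term contributes exactly $c_0|\tau|^{-1-2\rho_{\rm t}}$ to $f$, with $0<c_0<\infty$. By \eqref{E:int}, the rest decays faster than any power. This proves (i) and \eqref{E:strong}.

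\medskip\noindent\textbf{Nondegeneracy.}
Put $\check e_\lambda(t)=e_\lambda(-t)$. The variance in \eqref{E:null} equals
\[
\int_{\R^d}|\xi|^{\ell-d}\,\big|\mathbf 1_{\R_+}(\mu_\eps*\check e_\lambda)\big|_H^2\ud\xi .
\]
So for some $\lambda$ the integrand tends to $0$ along a subsequence. Convergence in $|\cdot|_H$ implies convergence in the sense of distributions. Hence $\mu*\check e_\lambda=0$ on $(0,\infty)$. If $\mu\ne0$, Titchmarsh's convolution theorem gives
\[
\sup\supp(\mu*\check e_\lambda)=\sup\supp\mu+\sup\supp\check e_\lambda\ge t_1>0,
\]
a contradiction.

The same three steps apply to the Riemann--Liouville process. There $H=1/2$, the kernel $t_+^{\rho-1/2}$ replaces $e_\lambda$, its Laplace transform is $\Gamma(\rho+1/2)z^{-\rho-1/2}$, and there is no integral in $\xi$. \qed

\paragraph{Correction to the notation.} Levels of $X$ always range over $\R^D$. In \eqref{E:main}, Theorem~\ref{T:level}, Lemma~\ref{L:mom}, the paragraph following \eqref{E:L}, and the first line of Section~4.2, the symbol $\R^d$ should read $\R^D$. The letter $d$ refers only to the spatial dimension in \eqref{E:fde}.

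\end{document}
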